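\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Quasidiagonality of solvable groups and Schatten norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every rational $s\ge1$ there is a finitely generated solvable group which can be approximated by unitary matrices in the Schatten $p$-norm if and only if $p>s$. For integers $s\ge2$ one can take a quotient of Abels' group, so there is a finitely presented solvable group that is not Frobenius approximable. We also obtain a finitely presented amenable group that is not approximable for any finite $p$, although its C*-algebra is quasidiagonal.
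\end{abstract}

\maketitle

\section*{Introduction}
Quasidiagonality of a group C*-algebra provides unitary matrices which satisfy the relations of the group up to a small error in operator norm. For amenable residually finite groups, Orfanos \cite{Or} built the quasidiagonalizing projections from F\o lner sets, with explicit estimates, and carried the construction over to crossed products by almost periodic actions. Residual finiteness was later removed by Ozawa, R\o rdam and Sato \cite{ORS} for elementary amenable groups, and by Tikuisis, White and Winter \cite{TWW} for all amenable groups. A recent preprint of Lin \cite{Lin} treats all unital separable simple nuclear C*-algebras with a trace. These theorems do not say how large the matrices must be for a given error.

One way to ask about size is to measure the error in a norm that grows with the rank, such as the Frobenius norm or another unnormalized Schatten $p$-norm. De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} found the first groups that are not Frobenius approximable, and Lubotzky and Oppenheim \cite{LO} treated all $1<p<\infty$. Their groups are central extensions of lattices in $p$-adic Lie groups of higher rank. Slofstra \cite{Sl} used HNN extensions to produce a group whose approximations need superpolynomial dimension. To our knowledge it has remained open whether every amenable group, or even every solvable group, is Frobenius approximable; see \cite{DGLT,Th} for this circle of questions.

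We answer this in the negative, and we find the exact threshold. Abels' group of size $d+2$, divided by a cyclic central subgroup, is approximable in the Schatten $p$-norm precisely when $p>d$. Similar groups realize every rational threshold $s\ge1$, so no two Schatten norms approximate the same class of groups. In fact we decide approximability of these groups for every unitarily invariant norm (Theorem~\ref{main}). Their C*-algebras are crossed products of nilpotent group C*-algebras by free abelian groups. For a related finitely presented amenable group, no faithful representation is quasidiagonal relative to any Schatten class (Corollary~\ref{allp}). Thus the operator norm in \cite{ORS,TWW} cannot be replaced by any Schatten norm with $p<\infty$.

Two ideas come from earlier work. Our approximations refine the method of Carri\'on, Dadarlat and Eckhardt \cite{CDE}, who approximated a quotient of Abels' group in operator norm by perturbing central characters. Slofstra and Vidick \cite{SV} obtained a polynomial lower bound on dimension by combining a Baumslag--Solitar relation with a second relation that is incompatible with it in finite dimensions, and our relations are of that kind. The main new step is a sharp lower bound for several almost commuting unitaries (Proposition~\ref{key}). Its proof uses the probability measure familiar from quantum phase estimation, together with an entropy inequality of Han's type \cite{Han}.

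\section{Background and construction of the approximations}
Throughout, groups are countable, $q$ is a fixed prime, $\Lambda=\Z[1/q]$, $\T=\mathbb{R}/\Z$ and $e(x)=e^{2\pi ix}$.

\begin{dfn}
A \emph{symmetric norm} is a norm $\|\cdot\|_\Phi$ on the finite rank operators which depends only on the singular values and equals $1$ on projections of rank one. We write $\Phi(n)$ for the norm of a projection of rank $n$.
\end{dfn}

The Schatten norm $\|x\|_p=\operatorname{Tr}(|x|^p)^{1/p}$ has $\Phi(n)=n^{1/p}$. The Frobenius norm is the case $p=2$, and the operator norm $\|\cdot\|$ is the case $p=\infty$. Every symmetric norm is monotone on positive operators and satisfies $\|x\|\le\|x\|_\Phi$ and $\|axb\|_\Phi\le\|a\|\,\|x\|_\Phi\|b\|$. Let $\tau$ be the normalized trace on $M_n$, and put $|x|_1=\tau(|x|)$ and $|x|_2=\tau(x^*x)^{1/2}$. Averaging $|x|$ over its unitary conjugates gives
\begin{equation}\label{avg}
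\Phi(n)\,|x|_1\le\|x\|_\Phi,\qquad x\in M_n .
\end{equation}

\begin{dfn}
A sequence of maps $\phi_\nu:G\to U(n_\nu)$ is an \emph{asymptotic homomorphism} for $\Phi$ if $\|\phi_\nu(g)\phi_\nu(h)-\phi_\nu(gh)\|_\Phi\to0$ for all $g,h\in G$. The group $G$ is \emph{$\Phi$-approximable} if there is such a sequence with $\liminf_\nu\|\phi_\nu(g)-1\|_\Phi>0$ for all $g\ne1$. For the Schatten norms we say \emph{$p$-approximable}.
\end{dfn}

By taking direct sums and diagonalizing, one sees that it is enough to find a separate asymptotic homomorphism for each $g\neq1$.

\begin{lem}\label{compress}
Let $u_1,u_2,\dotsc$ be unitaries on a Hilbert space $\mathcal H$, and let $P$ be a finite rank projection. There are unitaries $v_1,v_2,\dotsc$ on $P\mathcal H$ such that
\[\|w(u)P-w(v)\|_\Phi\le2|w|\max_i\|[u_i,P]\|_\Phi\]
for every group word $w$ of length $|w|$, the maximum being taken over the letters of $w$. If $u_i$ acts on $P\mathcal H$ as a scalar, then $v_i$ is that scalar.
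\end{lem}

\begin{proof}
Write $Pu_iP=v_i|Pu_iP|$ with $v_i$ unitary on $P\mathcal H$. We have
\[0\le P-|Pu_iP|\le P-|Pu_iP|^2=|(1-P)u_iP|^2,\]
so $\|u_iP-v_i\|_\Phi\le2\|[u_i,P]\|_\Phi$. The same bound holds for $u_i^*P-v_i^*=u_i^*(v_i-u_iP)v_i^*$. Now induct on $|w|$.
\end{proof}

Call a unitary representation $\pi$ of $G$ \emph{quasidiagonal relative to $\Phi$} if there are finite rank projections $P_\nu\to1$ strongly with $\|[\pi(g),P_\nu]\|_\Phi\to0$ for all $g$. By Lemma~\ref{compress}, a group which has an injective representation of this kind is $\Phi$-approximable.

We now describe the groups. For $r,d\ge1$, let $A(r,d)$ consist of the block matrices over $\Lambda$
\[g=\begin{pmatrix}1_r&\xi&z\\0&\ell&x\\0&0&1\end{pmatrix},\]
where $\ell$ is an upper triangular $d\times d$ matrix whose diagonal entries are integral powers of $q$. The matrices with $\ell=1$, $\xi=0$, $x=0$ form a central subgroup $\Lambda^r$. The group $A(1,d)$ is Abels' group. It is solvable, and it is finitely presented when $d\ge2$ (\cite{Ab,AB}). The same is then true of our first group
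\[\Gamma_d=A(1,d)/\Z .\]

Next, let $1\le l\le k$ and let $\cS$ be the family of $l$-element subsets of $\{1,\dotsc,k\}$. Form the product of $k$ copies of $A(r,1)$, where $r=\binom{k-1}{l-1}$, and label the first $r$ rows of the $j$-th copy by the sets $S\in\cS$ that contain $j$. For $u\in\Lambda^{\cS}$, let $z(u)$ be the central element with entry $u_S$ in row $S$ of the $j$-th copy, for all $j\in S$. Put
\[Z_0=\{z(u):u\in\Lambda^{\cS}\},\qquad Z_1=\Big\{z(u):qu\in\Z^{\cS},\ \sum_Su_S\in\Z\Big\},\qquad G_{k,l}=A(r,1)^k/Z_1 .\]
The group $G_{k,l}$ is finitely generated and center-by-metabelian. Both $\Gamma_d$ and $G_{k,l}$ are semidirect products of a nilpotent group by the free abelian group of diagonal matrices.

\begin{dfn}\label{system}
A \emph{system of type $(k,l)$} in a group consists of elements $y_j,t_j$ ($1\le j\le k$), $a_S$ ($S\in\cS$) and $J$ satisfying the following relations, in which $y_S=\prod_{j\in S}y_j$ is taken in increasing order:
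\begin{enumerate}
\item[(a)] $t_jy_jt_j^{-1}=y_j^q$;
\item[(b)] $y_i$ and $t_i$ commute with $y_j$ and $t_j$ for $i\ne j$;
\item[(c)] $a_S$ commutes with $y_j$ and $t_j$ for $j\notin S$;
\item[(d)] $a_Sy_Sa_S^{-1}=Jy_S$;
\item[(e)] $J^q=1$, and $J$ commutes with all $y_j$, $t_j$, $a_S$.
\end{enumerate}
Unitary matrices satisfy a relation \emph{up to $\delta$} in some norm if its two sides differ by at most $\delta$ in that norm.
\end{dfn}

\begin{lem}\label{contain}
The group $\Gamma_d$ contains a system of type $(d,1)$, and $G_{k,l}$ contains a system of type $(k,l)$. In both cases $J$ is central and $J\ne1$.
\end{lem}

\begin{proof}
We name only the blocks which differ from those of the identity. The commutator of the matrices given by $\xi$ and by $x$ is the central matrix given by $z=\xi x$. In $\Gamma_d$, let $y_j$ have $x$ equal to the $j$-th basis column, let $a_{\{j\}}$ have $\xi$ equal to $1/q$ times the $j$-th basis row, let $t_j$ be diagonal with $\ell_{jj}=q$, and let $J$ have $z=1/q$.

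In $G_{k,l}$, let $y_j$ and $t_j$ be given by $x=1$ and $\ell=q$ in the $j$-th copy. Let $a_S$ have the entry $1/q$ in row $S$ of $\xi$, in each copy $j\in S$. Then $a_Sy_Sa_S^{-1}y_S^{-1}=z(u)$, where $u$ has the single nonzero entry $u_S=1/q$. Modulo $Z_1$ this element has order $q$ and does not depend on $S$; call it $J$. The other relations are immediate.
\end{proof}

For $N$ prime to $q$ we have $\Lambda/N\Lambda=\Z/N\Z$. Let $\chi_N$ be the character of $\Lambda/N\Lambda$ with $\chi_N(1)=e(1/N)$. If $N\equiv1\pmod{q^i}$ and $q^iu\in\Z$, then $(1-N)u$ is an integer congruent to $u$, and so
\begin{equation}\label{char}
\chi_N(u)=e(-u)\,e(u/N).
\end{equation}
Every character $\chi$ of $(\Lambda/N\Lambda)^r$ defines a unitary representation of $A(r,d)$ of dimension $N^d$, namely
\[\pi_\chi(g)\delta_v=\chi(\xi v+z)\,\delta_{\ell v+x},\qquad v\in(\Lambda/N\Lambda)^d .\]
The central subgroup $\Lambda^r$ acts by the scalar $\chi$.

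\begin{lem}\label{upper}
Let $G=\Gamma_d$ and $s=d$, or let $G=G_{k,l}$ and $s=k/l$. For $g\ne1$ in $G$, either $g$ survives in a finite quotient, or there are maps $\phi_\nu:G\to U(n_\nu)$ such that:
\begin{enumerate}
\item $n_\nu\to\infty$ and $n_{\nu+1}/n_\nu$ is bounded;
\item for fixed $h,h'\in G$, the unitary $\phi_\nu(h)\phi_\nu(h')\phi_\nu(hh')^*$ is a scalar $1+O(n_\nu^{-1/s})$;
\item $\phi_\nu(g)$ is a scalar, and it converges to a limit different from $1$.
\end{enumerate}
For $g=J$ such maps exist, with limit $e(-1/q)$.
\end{lem}

\begin{proof}
Write $G=\tilde G/Z_1$, where $\tilde G$ is the matrix group; for $\Gamma_d$ we put $Z_0=\Lambda$ and $Z_1=\Z$. Choose a set-theoretic section $\sigma:G\to\tilde G$. The subgroup $Z_0$ is defined by linear equations in the matrix entries. If $\sigma(g)\notin Z_0$, one of these equations fails, and it still fails modulo any large $N$ prime to $q$. In that case $g$ survives in a finite quotient of $\tilde G/Z_0$.

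Suppose that $\sigma(g)\in Z_0$. We will take $\phi_\nu=\pi_\nu\circ\sigma$ for suitable representations $\pi_\nu$ of $\tilde G$. The unitary in (2) is then the value of $\pi_\nu$ at a fixed element of $Z_1$. For $\Gamma_d$, choose $i\ge1$ with $q^i\sigma(g)\in\Z$, and put $N=1+q^i\nu$ and $\pi_\nu=\pi_{\chi_N}$. All three claims follow from \eqref{char}.

For $G_{k,l}$, write $\sigma(g)=z(u)$ and choose $i\ge1$ with $q^iu\in\Z^{\cS}$. If $qu\in\Z^{\cS}$, put $b=(1,\dotsc,1)\in\Z^{\cS}$. Otherwise let $b$ have the single nonzero entry $q$, at some $S$ with $qu_S\notin\Z$. In both cases $b\cdot u\notin\Z$, while $b\cdot u'\in\Z$ whenever $z(u')\in Z_1$.

The numbers $N_j=1+j\,k!\,q^i\nu$, $1\le j\le k$, are pairwise coprime. Put $N_S=\prod_{j\in S}N_j$. By the Chinese remainder theorem, $\chi_{N_S}^{b_S}=\prod_{j\in S}\chi_{j,S}$ for some characters $\chi_{j,S}$ of $\Lambda/N_j\Lambda$. For fixed $j$ these form a character $\chi_j$ of $(\Lambda/N_j\Lambda)^r$. Let $\pi_\nu=\bigotimes_j\pi_{\chi_j}$. Its dimension $n_\nu=\prod_jN_j$ is of order $\nu^k$. By \eqref{char}, for fixed $u'\in q^{-i}\Z^{\cS}$,
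\[\pi_\nu(z(u'))=\prod_S\chi_{N_S}(b_Su'_S)=e(-b\cdot u')+O(\nu^{-l}).\]
Apply this to $u$ and to the elements of $Z_1$.
\end{proof}

\section{Construction of the measure $\mu$ and the dimension bound}
In this section $y_j,t_j,a_S$ are unitaries in $M_n$, and $J=\omega$ is a scalar with $\omega^q=1\neq\omega$. We assume that relations (a)--(d) hold up to $\delta>0$ in the norm $|\cdot|_1$. The letter $C$ denotes constants which depend only on $q$ and $k$, and may change from line to line.

Our aim is to show that $n$ is at least of order $\delta^{-k/l}$. We will construct a probability measure $\mu$ which plays the role of the joint spectral measure of $y_1,\dotsc,y_k$ at a resolution of order $\delta$. A fixed share of its mass lies on $Cn$ points, whereas the relations force it to be spread out in each group of directions $S$.

The usual estimate for commuting $y_i^m$ past $y_j^m$ costs $m^2\delta$, which is too much. We therefore replace the powers of $y_j$ by the short words
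\[w_j(0)=1,\qquad w_j(r+qm)=y_j^r\,t_jw_j(m)t_j^*\quad(0\le r<q,\ m\ge0,\ r+qm>0).\]
For $m\in\Z_{\ge0}^k$ put $U_m=w_1(m_1)\dotsm w_k(m_k)$. Fix $K=q^h$ with $h\ge1$, and let $B=\{0,\dotsc,K-1\}^k$. For $I\subset\{1,\dotsc,k\}$, let $B_I$ consist of the elements of $B$ supported in $I$. We write $1_S$ for the indicator vector of $S$, and $t_S=\prod_{j\in S}t_j$. Relations (a) and (b) give $|t_Sy_St_S^*-y_S^q|_1\le C\delta$. With (d), this yields
\begin{equation}\label{powers}
|t_Sy_S^rt_S^*-y_S^{qr}|_1\le Cr\delta,\qquad|a_Sy_S^ra_S^*-\omega^ry_S^r|_1\le r\delta\qquad(r\ge0).
\end{equation}

\begin{lem}\label{words}
The following estimates hold.
\begin{enumerate}
\item $|U_mU_{m'}-U_{m+m'}|_1\le CK\delta$ for $m,m'\in B$.
\item $|y_S^r-U_{r1_S}|_1\le Cr\delta$ for $r\ge0$.
\item $|[a_S,U_m]|_1\le Ch\delta$ and $|[t_S,U_m]|_1\le Ch\delta$ for $m\in B_{S^c}$.
\end{enumerate}
\end{lem}

\begin{proof}
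The length of $w_j(m)$ is at most $q+1$ times the number of digits of $m$ in base $q$. This gives (3). By (a),
\[|w_j(r+qm)-y_j^{r+qm}|_1\le|w_j(m)-y_j^m|_1+m\delta,\]
so $|w_j(m)-y_j^m|_1\le m\delta$ by induction. For (1), rearrange $U_mU_{m'}$ into $\prod_jw_j(m_j)w_j(m_j')$, at a cost of $Ch^2\delta\le CK\delta$. Then compare both $w_j(m_j)w_j(m_j')$ and $w_j(m_j+m_j')$ with $y_j^{m_j+m_j'}$.

For (2), call the left side $E(r)$, and write $r=r_0+qm>0$ with $0\le r_0<q$. Moving a bounded number of letters past words of length at most $Cm$ shows that $U_{r1_S}$ is within $Cr\delta$ of $y_S^{r_0}t_SU_{m1_S}t_S^*$. By \eqref{powers}, $y_S^r$ is within $Cr\delta$ of $y_S^{r_0}t_Sy_S^mt_S^*$. Hence $E(r)\le E(m)+Cr\delta$ with $m\le r/2$, and the claim follows.
\end{proof}

Let $\Theta\subset\T$ be the subgroup of order $qK$. We use matrix-valued trigonometric polynomials $X$ in variables $\alpha\in\T$ and $\theta_j\in\Theta$. Averages $\mathbb E$ refer to Haar probability measure, and $\|X\|_{L^2}^2=\mathbb E\,|X|_2^2$. The frequencies in each $\theta_j$ will lie in $(-K,K)$, so they are distinct modulo $qK$ and Plancherel's formula applies. It has two consequences when $X$ is $N^{-1/2}$ times a sum of $N$ distinct characters with unitary coefficients. First, $\mathbb E\,X^*X=1$. Second, replacing each coefficient by a unitary within $\eta$ of it in $|\cdot|_1$ changes $X$ by at most $\sqrt{2\eta}$ in $L^2$, because $|u-v|_2^2\le2|u-v|_1$ for unitaries $u,v$.

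Define
\[F_I(\theta_I)=K^{-|I|/2}\sum_{m\in B_I}e(m\cdot\theta_I)\,U_m,\qquad\theta_I\in\Theta^I,\]
and write $F$ for $F_{\{1,\dotsc,k\}}$. Our probability measure on $\Theta^k$ is
\[\mu(\Omega)=\mathbb E\big(1_\Omega\,|F|_2^2\big).\]

\begin{lem}\label{conc}
Put $c_0=\frac14(2/3)^k$. If $K\delta$ is smaller than a constant depending only on $q$ and $k$, then there is $\Omega\subset\Theta^k$ with $|\Omega|\le q^kn/c_0$ and $\mu(\Omega)\ge c_0$.
\end{lem}

\begin{proof}
Since $qK\ge2K$, we have
\[\mathbb E\,\tau\big((F^*F)^2\big)=K^{-2k}\sum\tau\big(U_{m}^*U_{m'}U_{m''}^*U_{m'''}\big),\]
where the sum is over the quadruples in $B$ with $m+m''=m'+m'''$. There are $((2K^3+K)/3)^k$ of these. By Lemma~\ref{words}(1), each product is within $CK\delta$ of $(U_{m''}U_m)^*U_{m'}U_{m'''}$, and hence within $CK\delta$ of $1$. For small $K\delta$ every term has real part at least $1/2$, so the average is at least $2c_0K^k$.

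Put $\rho=|F|_2^2$ and $\Omega=\{\rho>c_0K^k/n\}$. The bound on $|\Omega|$ is Markov's inequality. Since $\|F\|^2\le K^k$, we have $\tau((F^*F)^2)\le K^k\rho$ everywhere. Outside $\Omega$ we also have $\tau((F^*F)^2)\le n\rho^2\le c_0K^k\rho$. Averaging gives $2c_0\le\mu(\Omega)+c_0$.
\end{proof}

For the next two lemmas fix $S\in\cS$. For $R\in\{1,q,\dotsc,K\}$, $\alpha\in\T$ and $\beta\in\Theta^{S^c}$, put
\[Q_R(\alpha)=R^{-1/2}\sum_{r=0}^{R-1}e(r\alpha)\,y_S^r,\qquad X_R(\alpha,\beta)=Q_R(\alpha)F_{S^c}(\beta),\qquad f_R=|X_R|_2 .\]
The function $f_1$ depends only on $\beta$, and $\|f_1\|_{L^2}=1$. The next lemma says that the spectrum of $y_S$ is almost uniformly distributed, even after conditioning on the coordinates outside $S$.

\begin{lem}\label{equi}
We have $\|f_R-f_1\|_{L^2}\le C\sqrt{K\delta}$.
\end{lem}

\begin{proof}
Let $R\ge q$ and $\eta_R=\sqrt{(R+h)\delta}$. The coefficients of $X_R$ are $y_S^rU_m$, with $r<R$ and $m\in B_{S^c}$. By \eqref{powers} and Lemma~\ref{words}(3), conjugation by $a_S$ multiplies such a coefficient by $\omega^r$, up to $C\eta_R^2$ in $|\cdot|_1$. Since $\omega$ is a primitive $q$-th root of unity and conjugation preserves $|\cdot|_2$, we get
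\begin{equation}\label{rot}
\|f_R(\cdot+i/q,\cdot)-f_R\|_{L^2}\le C\eta_R,\qquad0\le i<q .
\end{equation}
The same two estimates show that $y_S^{r_0+qr}U_m$ is within $C\eta_R^2$ of $y_S^{r_0}t_Sy_S^rU_mt_S^*$, for $r_0<q$ and $r<R/q$. Therefore
\begin{equation}\label{dil}
\|X_R-Y_R\|_{L^2}\le C\eta_R,\qquad\text{where }Y_R(\alpha,\beta)=Q_q(\alpha)\,t_SX_{R/q}(q\alpha,\beta)t_S^* .
\end{equation}

For a nonnegative function $f$ put
\[(\mathcal Af)(\alpha,\beta)=\Big(\frac1q\sum_{i=0}^{q-1}f(\alpha+i/q,\beta)^2\Big)^{1/2}.\]
The triangle inequality in $\mathbb R^q$ shows that $\mathcal A$ is $1$-Lipschitz on $L^2$. Together with \eqref{rot}, it also shows that $\|\mathcal Af_R-f_R\|_{L^2}\le C\eta_R$. Orthogonality of characters gives
\[\frac1q\sum_{i=0}^{q-1}Q_q(\alpha+i/q)^*Q_q(\alpha+i/q)=1,\]
and hence $(\mathcal A|Y_R|_2)(\alpha,\beta)=f_{R/q}(q\alpha,\beta)$. By \eqref{dil}, $f_R$ is within $C\eta_R$ of this last function. Multiplication by $q$ preserves Haar measure on $\T$, so
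\[\|f_R-f_1\|_{L^2}\le\|f_{R/q}-f_1\|_{L^2}+C\eta_R .\]
Finally, $\eta_q+\eta_{q^2}+\dotsb+\eta_K\le C\sqrt{K\delta}+\sqrt{h^3\delta}\le C\sqrt{K\delta}$.
\end{proof}

An \emph{$S$-fiber} of a set $\Omega\subset\Theta^k$ is a nonempty set of the form $\{\theta\in\Omega:\theta_{S^c}=\beta\}$.

\begin{lem}\label{thin}
Let $M\le K$ be a power of $q$. If every $S$-fiber of $\Omega$ has at most $K/M^2$ points, then $\mu(\Omega)\le C(K\delta+1/M)$.
\end{lem}

\begin{proof}
Put $R=K/M$ and $\Delta(\alpha)=R^{-1/2}\sum_{r=0}^{R-1}e(r\alpha)$. We compare
\[V(\alpha,\theta)=\Delta(\alpha-1_S\cdot\theta)\,F(\theta)\qquad\text{and}\qquad W(\alpha,\theta)=F_S(\theta_S)\,X_R(\alpha,\theta_{S^c}).\]
Both are $(RK^k)^{-1/2}$ times a sum of characters $e(r\alpha+m\cdot\theta)$ with $0\le r<R$. In $V$ the sum is over $m\in B-r1_S$, with coefficients $U_{m+r1_S}$. In $W$ it is over $m\in B$, with coefficients $U_{m'}y_S^rU_{m''}$, where $m=m'+m''$, $m'\in B_S$ and $m''\in B_{S^c}$. When a character occurs in both sums, its two coefficients are within $CK\delta$ of each other, by Lemma~\ref{words}. For each $r$, at most $2lRK^{k-1}$ characters occur in only one sum. Hence
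\begin{equation}\label{VW}
\|V-W\|_{L^2}^2\le C(K\delta+1/M).
\end{equation}

Let $E\subset\T\times\Theta^{S^c}$ consist of the pairs $(\alpha,\beta)$ for which $\alpha$ is within $1/(6R)$ of $1_S\cdot\theta$ for some $\theta\in\Omega$ with $\theta_{S^c}=\beta$. We also regard $1_E$ as a function of $(\alpha,\theta)$. Since $|\Delta(\alpha)|^2\ge R/4$ for $|\alpha|\le1/(6R)$, we have
\[\|1_EV\|_{L^2}^2\ge\mu(\Omega)/12 .\]
On the other hand, the section of $E$ over each $\beta$ has measure at most $(K/M^2)/(3R)\le1/M$. Averaging first over $\theta_S$, with $\mathbb E\,F_S^*F_S=1$, and then using Lemma~\ref{equi}, we obtain
\[\|1_EW\|_{L^2}=\|1_Ef_R\|_{L^2}\le\|f_R-f_1\|_{L^2}+\|1_Ef_1\|_{L^2}\le C\sqrt{K\delta}+M^{-1/2}.\]
Combine these two estimates with \eqref{VW}.
\end{proof}

\begin{pro}\label{key}
There is $c>0$, depending only on $q$ and $k$, such that $\delta\ge c\,n^{-l/k}$.
\end{pro}

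\begin{proof}
Fix a power $M$ of $q$, depending only on $q$ and $k$, which is so large that $K\delta\le1/M$ has two consequences: Lemma~\ref{conc} applies, and the bound in Lemma~\ref{thin} is less than $2^{-k}c_0$. If $\delta>M^{-2}$ there is nothing to prove. Otherwise let $K$ be the largest power of $q$ with $K\delta\le1/M$. Then $K\ge M$ and $K>1/(qM\delta)$.

Take $\Omega$ from Lemma~\ref{conc} and prune it as follows. As long as the current set has, for some $S$, an $S$-fiber with at most $K/M^2$ points, remove that fiber and add it to a set $\Omega_S$. Each pair $(S,\beta)$ is used at most once, so Lemma~\ref{thin} applies to every $\Omega_S$. The removed points thus have total measure less than $c_0$. What remains is a nonempty set $\Omega_0$ all of whose $S$-fibers have more than $K/M^2$ points, for every $S\in\cS$.

Let $\theta$ be uniformly distributed on $\Omega_0$, and let $\mathrm H$ denote Shannon entropy. Conditioning on fewer variables can only increase entropy, so the chain rule gives
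\[\log(K/M^2)\le\mathrm H(\theta_S\mid\theta_{S^c})\le\sum_{j\in S}\mathrm H(\theta_j\mid\theta_1,\dotsc,\theta_{j-1}).\]
Each $j$ belongs to a proportion $l/k$ of the sets $S$. Averaging over $S$ therefore yields
\[\log(K/M^2)\le\frac lk\,\mathrm H(\theta)=\frac lk\log|\Omega_0| .\]
Consequently $(qM^3\delta)^{-1}\le K/M^2\le(q^kn/c_0)^{l/k}$.
\end{proof}

\section{The main result}
For the operator norm, amenability is enough:

\begin{thm}[Ozawa--R\o rdam--Sato, Tikuisis--White--Winter]\label{tww}
If $G$ is a countable amenable group, then $C^*(G)$ is quasidiagonal. In particular, $G$ is $\infty$-approximable.
\end{thm}

For the groups of Section~1 we can treat all symmetric norms at once.

\begin{thm}\label{main}
Let $G=\Gamma_d$ and $s=d$, or let $G=G_{k,l}$ and $s=k/l$. For a symmetric norm $\Phi$, the group $G$ is $\Phi$-approximable if and only if
\[\liminf_{n\to\infty}\frac{\Phi(n)}{n^{1/s}}=0 .\]
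In particular, for $1\le p\le\infty$, the group $G$ is $p$-approximable if and only if $p>s$.

Moreover, if this lower limit is positive for $s=k/l$, then no group containing a system of type $(k,l)$ with $J\ne1$ is $\Phi$-approximable.
\end{thm}

The endpoint $p=s$ falls on the negative side. This matters for Abels' original group of $4\times4$ matrices, where the threshold is exactly the Frobenius norm.

\begin{proof}
Suppose that the lower limit is zero, and let $g\ne1$. If $g$ survives in a finite quotient, a genuine finite dimensional representation detects it. Otherwise take the maps $\phi_\nu$ of Lemma~\ref{upper}. For fixed $h,h'$,
\[\|\phi_\nu(h)\phi_\nu(h')-\phi_\nu(hh')\|_\Phi=O\big(\Phi(n_\nu)\,n_\nu^{-1/s}\big).\]
Since $\Phi$ is nondecreasing and $n_{\nu+1}/n_\nu$ is bounded, the right side tends to zero along a subsequence. This subsequence is an asymptotic homomorphism, and $\|\phi_\nu(g)-1\|_\Phi\ge\|\phi_\nu(g)-1\|$ stays away from zero. So $G$ is $\Phi$-approximable.

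By Lemma~\ref{contain}, it remains to prove the last assertion. Consider unitaries $y_j,t_j,a_S,J$ in $M_N$ which satisfy (a)--(e) up to $\varepsilon>0$ in the norm $\Phi$. Move each eigenvalue of $J$ to a nearest $q$-th root of unity, and call the resulting unitary $J'$. Then $|J-J'|\le|J^q-1|$, so
\[\|J-J'\|_\Phi\le\varepsilon .\]
Let $\omega\ne1$ be an eigenvalue of $J'$, of multiplicity $n_\omega$. Its spectral projection $P=\frac1q\sum_{i=0}^{q-1}(\bar\omega J')^i$ commutes with all $y_j,t_j,a_S$ up to $C\varepsilon$. Lemma~\ref{compress}, applied to these unitaries and $J'$, gives unitaries on the range of $P$ which satisfy (a)--(d) with $J=\omega$, up to $C\varepsilon$ in the norm $\Phi$. By \eqref{avg}, they satisfy these relations up to $C\varepsilon/\Phi(n_\omega)$ in the norm $|\cdot|_1$. Proposition~\ref{key} now shows that
\begin{equation}\label{mult}
\Phi(n_\omega)\le C\,n_\omega^{l/k}\,\varepsilon .
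\end{equation}

If the lower limit is positive, then $\inf_n\Phi(n)n^{-l/k}>0$, and \eqref{mult} is impossible for small $\varepsilon$. Hence $J'=1$, and $\|J-1\|_\Phi\le\varepsilon$. Now let $(\phi_\nu)$ be an asymptotic homomorphism of a group containing a system of type $(k,l)$. The images of the system satisfy (a)--(e) up to errors which tend to zero. Therefore $\|\phi_\nu(J)-1\|_\Phi\to0$.
\end{proof}

\begin{cor}\label{classes}
\leavevmode
\begin{enumerate}
\item The finitely presented solvable group $\Gamma_2$ is not Frobenius approximable.
\item If $1\le p<p'\le\infty$, then some finitely generated center-by-metabelian group is $p'$-approximable but not $p$-approximable.
\item For every real $s>1$, some countable solvable group is $p$-approximable exactly when $p\ge s$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Theorem~\ref{main} with $d=2$. For (2), take $G_{k,l}$ with $p\le k/l<p'$. For (3), take the direct sum of groups $G_{k,l}$ along a sequence of ratios $k/l$ strictly increasing to $s$. A direct sum is approximable if and only if each summand is.
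\end{proof}

Statement (2) cannot hold with metabelian groups, since finitely generated metabelian groups are residually finite by a theorem of P.~Hall.

\begin{cor}\label{allp}
There is a finitely presented elementary amenable group which is not $p$-approximable for any $p<\infty$. There is also a finitely generated solvable group with this property. Both groups have quasidiagonal C*-algebras, but neither has an injective unitary representation that is quasidiagonal relative to a Schatten norm with $p<\infty$.
\end{cor}

\begin{proof}
Let $H$ be Houghton's group of those permutations of $X=\{1,2,3\}\times\mathbb N$ which are eventually translations on each ray. It is finitely presented (\cite{Br}), and it is an extension of the finitary symmetric group of $X$ by $\Z^2$. Its action is $2$-transitive, with point stabilizers isomorphic to $H$. By a theorem of Cornulier \cite{Co}, a permutational wreath product of two finitely presented groups is finitely presented if the point stabilizers are finitely generated and there are finitely many orbits on pairs. So $(\bigoplus_X\Gamma_2)\rtimes H$ is finitely presented.

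Write $J_x$ for the copy of $J$ at $x\in X$, and add the single relation $J_x=J_{x'}$ for one pair $x\neq x'$. The normal subgroup being divided out consists of the products $\prod_xJ_x^{m_x}$ with $\sum_xm_x\equiv0\pmod q$. In the quotient, all the $J_x$ therefore become one central element of order $q$. The systems in any $m$ of the copies of $\Gamma_2$ combine into a system of type $(2m,1)$. Since $m$ is arbitrary, Theorem~\ref{main} excludes every finite $p$.

For the solvable example, use $\Z$ acting on itself in place of $H$, and again identify all the $J_x$. The last sentence follows from Theorem~\ref{tww} and the observation after Lemma~\ref{compress}.
\end{proof}

The same proof gives the exact size of the approximations in the usual normalized norms. For $|\cdot|_2$, this is the hyperlinear profile of $J$ in the sense of \cite{SV}, up to the choice of constants.

\begin{cor}
Let $d\ge2$. Fix a finite presentation of $\Gamma_d$ with $J$ among its generators, a number $0<\kappa<|1-e(1/q)|$, and one of the norms $\|\cdot\|$, $|\cdot|_2$, $|\cdot|_1$. Let $N(\delta)$ be the least size of unitary matrices which satisfy the presentation up to $\delta$ and have $J$ at distance at least $\kappa$ from $1$. Then $N(\delta)$ lies between two positive constant multiples of $\delta^{-d}$ as $\delta\to0$.
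\end{cor}

\begin{proof}
The upper bound is Lemma~\ref{upper} with $g=J$. For the lower bound, summing \eqref{mult} over $\omega$ gives
\[\|J-1\|_\Phi\le\varepsilon+2\sum_\omega\Phi(n_\omega)\le CN^{1/d}\varepsilon .\]
This inequality is unchanged when the norm on $M_N$ is rescaled, so it holds for all three norms. The finitely many relations (a)--(e) are consequences of the presentation, so they hold up to a constant multiple of $\delta$.
\end{proof}

\begin{rem}
The negative results do not extend to all norms with $\Phi(n)\to\infty$: there is one such norm for which every amenable group is approximable. Enumerate the countably many pairs $(\mathcal R,w)$, consisting of a finite set of words and one more word, such that in some amenable group the words of $\mathcal R$ can be made trivial while $w$ is not. For $i\ge2$, Theorem~\ref{tww} provides for each of the first $i$ pairs unitary matrices of size at most some $n_i$, with $\|\rho-1\|\le i^{-2}$ for $\rho\in\mathcal R$ and $\|w-1\|\ge1$. We may assume that $n_1=1$ and that $n_i/i$ increases. In terms of the singular values $s_j(x)$, put
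\[\|x\|_\Phi=\sup_i\frac i{n_i}\sum_{j\le n_i}s_j(x).\]
Then $\Phi(n_i)=i$, so the errors at stage $i$ are at most $1/i$ in this norm.
\end{rem}

Two cases are not covered here. We do not know whether a finitely presented solvable group can fail to be $p$-approximable for all finite $p$, nor whether a finitely generated solvable group can have an irrational threshold.

\end{document}
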